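\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ov}{\overline}
\newcommand{\Xb}{\overline{X}}
\newcommand{\Ds}{D^{\mathrm{sing}}}
\newcommand{\ddb}{\partial\bar\partial}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\im}{im}

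\title[Singularities of the biextension metric]{Singularities of the biextension metric for arbitrary variations of Hodge structure of weight $-1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the singularities of the biextension metric along a normal crossings divisor, for every polarized variation of Hodge structure of weight $-1$. The height differs from a homogeneous rational function of the $-\log|q_j|$ by a bounded function, and this difference is smooth on a real blow-up of the base. Burgos Gil, Holmes and de Jong proved the boundedness for families of abelian varieties. We deduce that the derivative of the height and all powers of the curvature form are locally integrable, which answers a question of theirs in all dimensions. We also compute the integral of the top power of the curvature form, and show that it can be transcendental.
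\end{abstract}

\maketitle

\section{Introduction}

\subsection{Families of cycles}
We begin with the geometric situation that motivates this paper. Let $X$ be a smooth complex variety of dimension $n$, and let $Y\to X$ be a smooth projective family of relative dimension $d$. Take two families of homologically trivial cycles in the fibres, with disjoint supports and with codimensions adding up to $d+1$. Their archimedean height pairing is a smooth function $h\colon X\to\RR$. Suppose that $X=\Xb\setminus D$, with $\Xb$ smooth and $D$ a normal crossings divisor. Choose a coordinate polydisk $U\subset\Xb$ in which $D$ has the equation $q_1\cdots q_k=0$, with $k\ge1$, and put
\[
x_j=-\log|q_j|\qquad(1\le j\le k).
\]

Pearlstein \cite{Pe06} found the growth of $h$ along curves. There is a rational function $f$, homogeneous of weight one, such that $h=-f(m_1,\dots,m_k)\log|t|+O(1)$ on any test curve with coordinate $t$ on which $q_j$ vanishes to order $m_j>0$. The bound depends on the curve. For divisors on a family of curves, Burgos Gil, Holmes and de Jong \cite{BHJ} proved the uniform estimate
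\begin{equation}\label{eq:uniform}
h=f(x_1,\dots,x_k)+O(1)
\end{equation}
near the origin of $U$. They also asked whether $\partial h$, $\ddb h$ and their powers are locally integrable, and they treated the case $n=1$. We prove \eqref{eq:uniform} and the integrability for cycles of any codimension and for any $n$.

\subsection{Admissible biextension variations}
These questions belong to Hodge theory \cite{Ha90,Ha13}. Let $\bH$ be a torsion-free polarized variation of Hodge structure of weight $-1$ on $X$, and let $\nu,\mu$ be admissible normal functions for $\bH$. Pulling back the Poincar\'e bundle gives a hermitian line bundle $\cP_{\nu,\mu}$ on $X$. We write $\cP_\nu=\cP_{\nu,\nu}$. A nowhere vanishing section $s$ of $\cP_{\nu,\mu}$ corresponds to a variation of mixed Hodge structure with weight graded pieces $\ZZ(0),\bH,\ZZ(1)$. We call $s$ \emph{admissible} if this variation is admissible, and we call $h=-\log\|s\|$ its \emph{height}. If $\mu=\nu$, then $h$ is plurisubharmonic \cite[Theorem 13.1]{Ha13}, \cite[Theorem 8.2]{PP}.

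The main theorem of \cite{BHJ} is \eqref{eq:uniform} for $\bH$ of type $(-1,0),(0,-1)$ with unipotent monodromy. Its proof uses that the imaginary part of the period matrix is, up to a bounded term, a linear combination of positive semidefinite matrices. No such description is available for other Hodge types.

For general $\bH$ the following is known. Hayama and Pearlstein \cite{HP} showed that $h$ is locally integrable. Brosnan and Pearlstein \cite{BP} showed that $f$ is continuous on $\RR^k_{\ge0}$, and that the metric is continuous outside $\Ds$ on a suitable $\QQ$-line bundle on $\Xb$, the \emph{Lear extension}. They also obtain \eqref{eq:uniform} when $\mu=\nu$ and $f$ is linear. Kato, Nakayama and Usui \cite{KNU08,KNU18} study degenerations in terms of the ratios of the $x_j$. They prove convergence on their space of ratios for mild degenerations, which for a biextension means that $f=0$. Hain's conjectures on the height jump and on integrability over curves are settled in \cite{BP,BHJ2,PP}. We are not aware of a proof of \eqref{eq:uniform} for non-linear $f$ and general $\bH$. The Ceresa cycle near the boundary of $\ov{\mathcal M}_g$ is an important example with non-linear $f$, see \cite{BP,Ha13,dJS}.

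\subsection{Statement of the main results}
For $0<\epsilon\le e^{-1}$ let $U_\epsilon\subset U$ be the closed polydisk of radius $\epsilon$, and write $q'=(q_{k+1},\dots,q_n)$. The set $U_\epsilon\cap X$ is the union of $k!$ \emph{sectors}, one for each ordering of $x_1,\dots,x_k$. On the sector $x_1\ge\dots\ge x_k$ we put $x_{k+1}=1$ and introduce coordinates $t_j,\theta_j$ by
\begin{equation}\label{eq:coord}
t_j=x_{j+1}/x_j,\qquad x_j=(t_j\cdots t_k)^{-1},\qquad q_j=e^{-(x_j+\ii\theta_j)}\qquad(1\le j\le k).
\end{equation}
This identifies the sector with the locus $t_1\cdots t_k\ne0$ in the compact manifold with corners
\[
\Sigma_\epsilon=[0,1]^{k-1}\times[0,-1/\log\epsilon]\times(\RR/2\pi\ZZ)^k\times\ov\Delta{}_\epsilon^{\,n-k}.
\]
The other sectors are obtained by renumbering.

\begin{theorem}\label{thm:main}
Let $\bH$ be of arbitrary Hodge type, with no condition on the monodromy. Let $s$ be an admissible section of $\cP_{\nu,\mu}$ on $U\cap X$, with height $h$. There is a unique continuous function $f_s$ on $\RR^k_{\ge0}$, homogeneous of weight one, such that for small $\epsilon$ the function
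\[
b=h-f_s(x_1,\dots,x_k)
\]
is bounded on $U_\epsilon\cap X$. Moreover:
\begin{enumerate}
\item On each sector, $b$ extends to a $C^\infty$ function on $\Sigma_\epsilon$. It also extends continuously over $U_\epsilon\setminus\Ds$.
\item Every iterated derivative of $b$ along the vector fields $x_jq_j\partial_{q_j}$ $(j\le k)$, $\partial_{q_l}$ $(l>k)$ and their conjugates is bounded on $U_\epsilon\cap X$.
\item There are functions $c_m(x,q')$, rational and homogeneous of weight $-m$ in $x$, such that for every $r\ge0$ we have, uniformly on $U_\epsilon\cap X$,
\[
h=f_s(x)+\sum_{m=0}^{r-1}c_m(x,q')+O\big((\min_j x_j)^{-r}\big).
\]
\item The function $f_s$ is Lipschitz, and it is convex if $\mu=\nu$. On $\RR^k_{>0}$ it is a quotient of homogeneous polynomials with rational coefficients, whose denominator depends only on $\bH$ and has no zeros there.
\end{enumerate}
\end{theorem}

The function $f_s$ is Pearlstein's function, and it is computed from the monodromy in Lemma \ref{lem:f}. The smoothness in (1), and items (2) and (3), go beyond \cite{BHJ} for abelian varieties as well. An example in \cite[\S3.2]{BHJ} shows that $b$ need not be continuous along $\Ds$. The next statement says exactly when the metric on $\cP_\nu$ is.

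\begin{corollary}\label{cor:cont}
Let $\mu=\nu$. The metric extends continuously to the Lear extension near the origin of $U$ if and only if $f_s$ is linear.
\end{corollary}

Brosnan and Pearlstein ask when the metric extends, and prove that linearity is necessary. For unipotent monodromy they show that $f_s$ is linear exactly when the singularity of $\nu$ in local intersection cohomology vanishes \cite[\S1]{BP}.

We turn to integrability. We write $[\beta]$ for the current defined by a locally integrable form $\beta$.

\begin{theorem}\label{thm:int}
Let $h_\alpha=f_\alpha+b_\alpha$ be finitely many heights as in Theorem \ref{thm:main}, possibly for different variations $\bH$. Let $\beta$ be any wedge product of factors of the form $b_\alpha$, $\partial b_\alpha$, $\bar\partial b_\alpha$, $\ddb b_\alpha$, $\ddb h_\alpha$. Then, near the origin of $U$:
\begin{enumerate}
\item the form $(x_1+\dots+x_k)^a\beta$ is integrable for every $a<2$;
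\item the forms $h_\alpha\beta$, $\partial h_\alpha\wedge\beta$ and $\bar\partial h_\alpha\wedge\beta$ are integrable;
\item the form $\beta$ has no residue, that is, $d[\beta]=[d\beta]$.
\end{enumerate}
Item \textup{(1)} can fail for $a=2$.
\end{theorem}

Now assume that $\Xb$ is projective and that $D=\sum_iD_i$ has simple normal crossings. Let $L$ be the Lear extension of $\cP_\nu$ and let $\omega=c_1(\cP_\nu)$ be the curvature form on $X$. If $n=1$, then $\int_X\omega=\deg L$, as conjectured by Hain. If $n>1$, there are correction terms, first seen in \cite{BKK}. They come from the \emph{height jump}
\[
J(x)=\sum_jx_jf_s(\mathbf e_j)-f_s(x),
\]
where the $\mathbf e_j$ are the unit vectors. A \emph{stratum} is a connected component $Z$ of $\bigcap_{i\in I}D_i$ for some set $I=I(Z)$. We allow $I=\emptyset$ and $Z=\Xb$. Each stratum has a height jump $J_Z$ on $\RR^I_{\ge0}$, see \S\ref{sec:lear}. As $J_Z$ is Lipschitz, we can fix an integer $B>0$ such that all the functions $f_Z(x)=B\sum_{i\in I}x_i-J_Z(x)$ are non-decreasing in each variable. Put
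\[
K_Z=\{m\in\RR^I_{\ge0}:\langle m,x\rangle\le f_Z(x)\text{ for all }x\in\RR^I_{\ge0}\}\subset[0,B]^I.
\]

\begin{theorem}\label{thm:cw}
With this notation,
\begin{equation}\label{eq:cw}
\int_X\omega^n=\sum_Z\frac{n!}{(\dim Z)!}\int_{K_Z}\Big(\big(L-BD+\sum_{i\in I(Z)}m_iD_i\big)^{\dim Z}\cdot Z\Big)\,dm,
\end{equation}
where the term for $Z=\Xb$ is $(L-BD)^n$. For $n=2$ this reads
\begin{equation}\label{eq:surf}
\int_X\omega^2=L^2-\sum_{p\in\Ds}\int_0^\infty\Big(\frac{d}{dt}J_p(t,1)\Big)^2dt.
\end{equation}
\end{theorem}

Botero, Burgos Gil, Holmes and de Jong \cite{BBHJ} express integrals of this kind as degrees of b-divisors, for metrics with toroidal singularities, and apply this to universal abelian varieties. For the Gross--Schoen cycle, Gao and Zhang \cite{GZ} identify the integral with the volume of an adelic line bundle. Formula \eqref{eq:cw} is modelled on Aluffi's formula for Segre classes of monomial schemes \cite{Al}, and on the computation of Monge--Amp\`ere masses by Newton polyhedra, see \cite{Ra}. It shows that the rationality of $\int_X\omega$ over curves does not persist in higher dimension.

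\begin{corollary}\label{cor:trans}
There is a section $\nu$ of a principally polarized abelian scheme of relative dimension two over a surface $X$ such that $\int_X\omega^2\in\QQ+\frac{16}{9}\log2$. In particular this integral is transcendental.
\end{corollary}

\subsection{Overview of the paper}
In Section \ref{sec:prelim} we write the height as a quotient of two determinants and compare their leading terms along the strata of $D$. This is the only place where Hodge theory is used, apart from the semipositivity of $\omega$ and the extension theorem of \cite{BP}. In Section \ref{sec:tech} we show that $h/x_1$ is smooth on $\Sigma_\epsilon$ and agrees with $f_s/x_1$ on every face $t_j=0$. The difference is then divisible by $t_1\cdots t_k=1/x_1$, which gives \eqref{eq:uniform}. The coordinates $t_j$, and the treatment of the $q_j$ as flat functions of them, come from \cite{CKS,CK89,Ka85}. Section \ref{sec:proofs} contains the proofs of the main results.

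We write $\ii=\sqrt{-1}$, $dd^c=\frac{\ii}{\pi}\ddb$, and $t^d=\prod_jt_j^{d_j}$ for $d\in\ZZ^k$. A function on $\Sigma_\epsilon$ is called smooth if it is $C^\infty$ up to the boundary. We shrink $U$ when necessary.

\section{Preliminary results}\label{sec:prelim}

\subsection{The biextension metric}
Let $(V,W,F)$ be a mixed Hodge structure with graded pieces $\Gr^W_0=\QQ(0)$, $\Gr^W_{-1}=H$ and $\Gr^W_{-2}=\QQ(1)$. Put $2g=\dim H$. Let $\pr\colon V\to\QQ$ be the projection to $\Gr_0^W$, let $e$ be the given generator of $W_{-2}$, and put $\eta(v)=\pr(v)e$. The \emph{height} of $V$ is the unique real number $h$ such that $\exp(-\frac{\ii h}{2\pi}\eta)F$ is split over $\RR$. For a section $s$ of $\cP_{\nu,\mu}$, the function $-\log\|s\|$ is the height of the fibres of the corresponding variation. These are the normalizations of \cite[\S\S1--2]{BP}.

Choose a basis $v_0,\dots,v_g$ of $F^0$ with $\pr(v_0)=1$ and $v_1,\dots,v_g\in W_{-1}$. Let $u\in\bigwedge^gH_\CC$ be the image of $v_1\wedge\dots\wedge v_g$, and let $w=v_0\wedge\dots\wedge v_g\in\bigwedge^{g+1}V_\CC$. We call $(u,w)$ a \emph{frame} of $F$. It is unique up to a common scalar. The definition makes sense for any filtration with the same numbers $\dim\Gr_F^p\Gr^W_m$.

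We fix a real generator of $\bigwedge^{2g}H_\CC$ and so identify this line with $\CC$. We identify $\bigwedge^{2g+2}V_\CC$ with the same line by $\xi\mapsto e_0\wedge e\wedge\xi$, where $\pr(e_0)=1$.

\begin{lemma}\label{lem:det}
We have $h=(-1)^g\pi\ii\,(w\wedge\ov w)/(u\wedge\ov u)$.
\end{lemma}

\begin{proof}
By the definition of $h$ there is a real decomposition $V_\RR=\RR e_0\oplus H_\RR\oplus\RR e$ in which $w=v_0\wedge u$ with $v_0=e_0+\frac{\ii h}{2\pi}e$. Then $w\wedge\ov w=(-1)^gv_0\wedge\ov v_0\wedge u\wedge\ov u$ and $v_0\wedge\ov v_0=-\frac{\ii h}{\pi}e_0\wedge e$. Finally $u\wedge\ov u\ne0$, because $H_\CC=F^0\oplus\ov{F^0}$.
\end{proof}

If $H$ is polarized, then $|u\wedge\ov u|$ is the square of the Hodge norm of $u$, up to a positive constant that depends only on the polarization form. To see this, take for $v_1,\dots,v_g$ lifts of an orthonormal basis of $F^0H_\CC$ adapted to the Hodge decomposition.

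\subsection{Nilpotent orbit theorem}
In the rest of this section $\bV$ is an admissible biextension variation on $U\cap X$ with unipotent monodromy. Let $V$ be its space of multivalued flat sections, let $N_1,\dots,N_k$ be the monodromy logarithms, and put $N(z)=\sum_jz_jN_j$. With $q_j=e^{2\pi\ii z_j}$, the Hodge filtration is $e^{N(z)}\Psi(q)$ for a single-valued map $\Psi$. The $N_j$ act as derivations on exterior powers. We use the following standard results.

\begin{theorem}\label{thm:known}
\leavevmode
\begin{enumerate}
\item The map $\Psi$ extends holomorphically to $U$, and the numbers $\dim\Gr^p_{\Psi(q)}\Gr^W_m$ are constant on $U$. We put $F=\Psi(0)$.
\item For $x\in\RR^k_{\ge0}$ the operator $N(x)$ has a weight filtration relative to $W$. If $M$ is this filtration for $x=(1,\dots,1)$, then $(V,M,F)$ is a mixed Hodge structure. The $W_m$ are mixed Hodge substructures, and the $N_j$ are morphisms of type $(-1,-1)$.
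\item For $\operatorname{Im}z_j\gg0$ the filtrations $e^{N(z)}F$ define a polarized variation of Hodge structure on $H$. For $x\in\RR^k_{\ge0}$ the monodromy filtration of $N(x)$ on $H$, and hence on its exterior powers, depends only on the set $\{j:x_j>0\}$.
\end{enumerate}
\end{theorem}

For (1) and (2) see \cite[\S\S1, 4, 5]{Ka86} and \cite[\S6]{Pe00}. For (3) see \cite{Sch} and \cite[Theorem 3.3]{CK82}. The next lemma is the normal form of \cite{CK89,Pe00}, and we recall its proof.

\begin{lemma}\label{lem:normal}
There is a holomorphic family $\gamma(q)$, $q\in U$, of unipotent automorphisms of $V_\CC$ preserving $W$, such that $\gamma(0)=1$, $\Psi(q)=\gamma(q)F$, and $\gamma(q)$ commutes with $N_j$ whenever $q_j=0$.
\end{lemma}

\begin{proof}
Deligne's bigrading of $(V,M,F)$ gives a grading of $V_\CC$ that splits $F$, for which the $W_m$ are graded and the $N_j$ have degree $-1$. Let $\mathfrak g=\bigoplus_a\mathfrak g^a$ be the Lie algebra of endomorphisms preserving $W$, and let $\mathfrak n=\bigoplus_{a<0}\mathfrak g^a$. The automorphisms preserving $W$ act transitively on the filtrations with given numbers $\dim\Gr^p_F\Gr^W_m$, and $\mathfrak n$ is complementary to the stabilizer of $F$. So $\Psi(q)=\gamma(q)F$ with $\gamma\colon U\to\exp\mathfrak n$ holomorphic and $\gamma(0)=1$. Griffiths transversality says that
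\[
\gamma^{-1}N_j\gamma+2\pi\ii\,q_j\gamma^{-1}\partial_{q_j}\gamma\in\mathfrak n\cap F^{-1}\mathfrak g=\mathfrak g^{-1}.
\]
Thus $\gamma^{-1}N_j\gamma-N_j\in\mathfrak g^{-1}$ when $q_j=0$. This element also lies in $\bigoplus_{a\le-2}\mathfrak g^a$, so it vanishes.
\end{proof}

We now define $f=f_s$ as in \cite[Theorem 5.19]{Pe06}. We also need a splitting compatible with $F^0$.

\begin{lemma}\label{lem:f}
Let $x\in\RR^k_{\ge0}$ and $N=N(x)$.
\begin{enumerate}
\item There is a unique $f(x)\in\RR$ such that $Ne_0=f(x)e$ for some $e_0\in V_\RR$ with $\pr(e_0)=1$.
\item There are a vector $v_0\in F^0$ with $\pr(v_0)=1$ and $Nv_0=f(x)e$, and an $N$-stable complement $H'$ of $\CC e$ in $W_{-1,\CC}$ that contains $F^0\cap W_{-1,\CC}$.
\item The function $f$ is homogeneous of weight one, and has the rationality property of Theorem \ref{thm:main}\textup{(4)}.
\end{enumerate}
\end{lemma}

\begin{proof}
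On $V/W_{-2}$ and on $W_{-1}$ the filtration $W$ has two adjacent weights, and $N$ has a relative weight filtration. By \cite[Proposition 2.16]{SZ}, $N$ is strict for $W$ on both spaces. This means that $\pr$ is non-zero on $N^{-1}(W_{-2})$ and that $e\notin NW_{-1}$. Item (1) follows.

For (2) we use that morphisms of mixed Hodge structures are strict for $F$. The surjection $N^{-1}(W_{-2})\to\RR(0)$ gives $v_0\in F^0$ with $\pr(v_0)=1$ and $Nv_0\in\CC e$. Since $e\notin NW_{-1}$, we have $Nv_0=Ne_0$. The injection $\RR(1)\to W_{-1}/NW_{-1}$ shows that $e\notin(F^0\cap W_{-1,\CC})+NW_{-1,\CC}$. Take for $H'$ a hyperplane of $W_{-1,\CC}$ containing this sum but not $e$.

Homogeneity is clear. By Theorem \ref{thm:known}(3), the rank $r$ of $N(x)$ on $H$ is constant on $\RR^k_{>0}$. By (2), the operator $N(x)-f(x)\eta$ on $V$ has rank $r$ as well. Choose a rational basis adapted to $W$, and let $\delta(x)$ be an $r\times r$ minor of $N(x)$ on $H$. Bordering it by the column for $\Gr^W_0$ and the row for $e$ gives a vanishing minor of $N(x)-f(x)\eta$. Hence $\pm f\delta$ is a minor of $N(x)$, so $f\delta\in\QQ[x]$. We can take $\sum_\delta\delta^2$ as the denominator of $f$.
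\end{proof}

\subsection{The norm of a section}
Fix a frame $(u,w)$ of the limit filtration $F$. Applying $e^{N(z)}\gamma(q)$ to it gives a frame of the Hodge filtration at $q$. We have $z_j-\ov z_j=\ii x_j/\pi$, and unipotent maps act trivially on top exterior powers. So Lemma \ref{lem:det} gives $h=P(x,q)/Q(x,q)$, where
\begin{equation}\label{eq:PQ}
\begin{aligned}
Q(x,q)&=\big(e^{\frac{\ii}{\pi}N(x)}\gamma(q)u\big)\wedge\ov{\gamma(q)u},\\
P(x,q)&=(-1)^g\pi\ii\,\big(e^{\frac{\ii}{\pi}N(x)}\gamma(q)w\big)\wedge\ov{\gamma(q)w}.
\end{aligned}
\end{equation}
We regard $P$ and $Q$ as polynomials in independent variables $x_1,\dots,x_k$, with coefficients in $C^\infty(U)$. For families of curves, compare the quotient of Symanzik polynomials in \cite{ABBF}.

Put $E=\bigwedge^gH$, with its limit mixed Hodge structure. Let $M^j_\bullet$ be the monodromy filtration of $N_1+\dots+N_j$ on $E$, centred at zero. Let $\rho_j$ be the least integer with $u\in M^j_{\rho_j}$, and put $\rho=(\rho_1,\dots,\rho_k)$.

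\begin{lemma}\label{lem:top}
We have $u\notin\sum_{j=1}^kM^j_{\rho_j-1}$. If $N=x_1N_1+\dots+x_jN_j$ with $x_1,\dots,x_j>0$, then $\rho_j\ge0$ and $N^{\rho_j+1}u=0$.
\end{lemma}

\begin{proof}
Since $\dim F^0H_\CC=g$, the line $\CC u$ is the last non-zero step $F^pE_\CC$ of the Hodge filtration. By strictness, $F^p$ of a sum of mixed Hodge substructures is the sum of their $F^p$. Hence, if $u$ lies in such a sum, it lies in one of the summands. By Theorem \ref{thm:known}(3) we have
\[
M^j_l=\sum_{a\ge0}\im N^a\cap\ker N^{l+a+1}\subset\ker N^{l+1}+\im N,
\]
where $\ker N^m=0$ for $m\le0$. In particular each $M^j_l$ is a substructure, and the first claim follows. We have $F^p\cap\im N=NF^{p+1}=0$, so $u\notin\im N$. Therefore $u\in\ker N^{\rho_j+1}$.
\end{proof}

\begin{proposition}\label{prop:lead}
Let $1\le j\le k$ and let $q\in U$ satisfy $q_1=\dots=q_j=0$. Then $Q(\cdot,q)$ and $P(\cdot,q)$ have total degree at most $\rho_j$ and $\rho_j+1$ in $x_1,\dots,x_j$. Their homogeneous parts $Q_j$ and $P_j$ of these degrees satisfy
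\[
P_j(x,q)=f(x_1,\dots,x_j,0,\dots,0)\,Q_j(x,q)\qquad(x\in\RR^k_{>0}).
\]
\end{proposition}

\begin{proof}
Write $x=x'+x''$ with $x'=(x_1,\dots,x_j,0,\dots,0)$, and put $N=N(x')$. By Lemma \ref{lem:top} there is $u_\infty\in E_\CC$ such that
\[
e^{\frac{\ii}{\pi}\lambda N}u=\lambda^{\rho_j}u_\infty+O(\lambda^{\rho_j-1})\qquad(\lambda\to\infty).
\]
Apply Lemma \ref{lem:f}(2) to $x'$, and identify $H'$ with $H_\CC$ as an $N$-module. Then $w=v_0\wedge u$, and so
\[
e^{\frac{\ii}{\pi}\lambda N}w=\Big(v_0+\frac{\ii}{\pi}\lambda f(x')e\Big)\wedge e^{\frac{\ii}{\pi}\lambda N}u=\frac{\ii}{\pi}\lambda^{\rho_j+1}f(x')\,e\wedge u_\infty+O(\lambda^{\rho_j}).
\]
The map $\gamma'=e^{\frac{\ii}{\pi}N(x'')}\gamma(q)$ fixes $e$, and it commutes with $N$ by Lemma \ref{lem:normal}. Put $c=\gamma'u_\infty\wedge\ov{\gamma(q)u}$. With our identifications, $e\wedge\gamma'u_\infty\wedge\ov{\gamma(q)w}=(-1)^{g+1}c$. Substituting in \eqref{eq:PQ} gives
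\[
Q(\lambda x'+x'',q)=c\lambda^{\rho_j}+O(\lambda^{\rho_j-1}),\qquad P(\lambda x'+x'',q)=f(x')\,c\lambda^{\rho_j+1}+O(\lambda^{\rho_j}).
\]
As $x\in\RR^k_{>0}$ is arbitrary, this proves all the claims.
\end{proof}

\begin{proposition}\label{prop:lower}
There is $c>0$ such that $t^\rho|Q(x,0)|\ge c$ for $x_1\ge\dots\ge x_k\gg0$.
\end{proposition}

\begin{proof}
We use the norm estimates of Cattani--Kaplan--Schmid \cite[\S5]{CKS} and Kashiwara \cite[Theorems 3.4.1 and 3.4.2]{Ka85}, for the polarized variation $e^{N(z)}F$ on $E$. They give a decomposition $E_\CC=\bigoplus_{l\in\ZZ^k}E_l$ with $M^j_m=\bigoplus_{l_j\le m}E_l$ and the following property. For $v=\sum_lv_l$, the square of the Hodge norm of $e^{N(z)}v$ at $z=\ii x/2\pi$ is comparable to $\sum_l|v_l|^2t^{-l}$, uniformly for $x_1\ge\dots\ge x_k\gg0$.

The vector $u$ lies in $\bigcap_jM^j_{\rho_j}$. Its component in $E_\rho$ is non-zero, since otherwise $u\in\sum_jM^j_{\rho_j-1}$, contrary to Lemma \ref{lem:top}. Finally, $|Q(x,0)|$ is a constant times the square of the Hodge norm of $e^{N(z)}u$.
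\end{proof}

\section{Heightlike functions}\label{sec:tech}

\subsection{Some definitions}
In this section we work on the sector $x_1\ge\dots\ge x_k$ and write $\Sigma=\Sigma_\epsilon$. By a \emph{face} of $\Sigma$ we mean one of the sets $\{t_j=0\}$. We use Hadamard's lemma in this form: a smooth function that vanishes on several faces is the product of the corresponding $t_j$ and a smooth function.

Let $\cF_j\subset C^\infty(\Sigma)$ be the ideal of functions vanishing to infinite order on each of the faces $t_j=0,\dots,t_k=0$. Then $\cF_1\subset\dots\subset\cF_k$. The ideal $\cF_j$ is stable under the coordinate derivatives and under division by $t_j,\dots,t_k$. In particular it is stable under multiplication by $x_j$. Since $|q_j|=\exp(-1/(t_j\cdots t_k))$, we have $q_j\in\cF_j$, and the map $q\colon\Sigma\to U$ is smooth. Put
\[
\cA=\{\varphi\in C^\infty(\Sigma):\partial_{\theta_j}\varphi\in\cF_j\text{ for }j=1,\dots,k\}.
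\]
This is an algebra. It contains the $t_j$ and the pull-backs of smooth functions on $U$. It is stable under the coordinate derivatives and under inversion of functions without zeros. Vanishing to infinite order on a face can be tested on the dense part of that face where the other $t_i$ are non-zero. Therefore
\begin{equation}\label{eq:sat}
\varphi\in C^\infty(\Sigma)\ \text{ and }\ t^d\varphi\in\cA\text{ for some }d\in\ZZ^k_{\ge0}\quad\Longrightarrow\quad\varphi\in\cA.
\end{equation}

\begin{definition}
Let $P,Q\in C^\infty(U)[x_1,\dots,x_k]$, let $\rho\in\ZZ^k_{\ge0}$, and let $f\colon\RR^k_{\ge0}\to\RR$ be homogeneous of weight one. Suppose that these data satisfy the conclusions of Propositions \ref{prop:lead} and \ref{prop:lower}. A real function on $U\cap X$ of the form $h=P(x,q)/Q(x,q)$, with $x_j=-\log|q_j|$, is called \emph{heightlike}, with \emph{recession function} $f$.
\end{definition}

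\subsection{Statement of the technical lemma}

\begin{theorem}\label{thm:tech}
Let $h$ be heightlike with recession function $f$. For small $\epsilon$ there are $b\in\cA$ and smooth functions $\varphi_l$ on $[0,1]^{l-1}$, $1\le l\le k$, such that on the sector
\begin{equation}\label{eq:struct}
h=f(x)+b,\qquad f(x_1,\dots,x_j,0,\dots,0)=\sum_{l=1}^jx_l\,\varphi_l(t_1,\dots,t_{l-1})\quad(1\le j\le k).
\end{equation}
\end{theorem}

\subsection{Proof of the technical lemma}

\begin{lemma}\label{lem:smooth}
Let $R=\sum_\alpha R_\alpha(q)x^\alpha\in C^\infty(U)[x]$ and $d\in\ZZ^k$. Suppose that, for each $j$, the total degree of $R(\cdot,q)$ in $x_1,\dots,x_j$ is at most $d_j$ whenever $q_1=\dots=q_j=0$. Let $R_j$ be the part of $R$ of degree $d_j$ in these variables. Then $t^dR(x,q)$ extends to an element of $\cA$. If we start at a point of the sector and let $t_j\to0$ with the other coordinates of $\Sigma$ fixed, the limit is the value of $t^dR_j(x,(0,\dots,0,q_{j+1},\dots,q_n))$ at the starting point.
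\end{lemma}

\begin{proof}
We have $t^dx^\alpha=\prod_jt_j^{d_j-\alpha_1-\dots-\alpha_j}$. If no exponent is negative, then $R_\alpha t^dx^\alpha\in\cA$. Otherwise let $j$ be the first index with a negative exponent. By hypothesis $R_\alpha$ vanishes on $q_1=\dots=q_j=0$. So it lies in the ideal of $C^\infty(U)$ generated by the $q_i$ and $\ov q_i$ with $i\le j$, and its pull-back lies in $\cF_j$. Only $t_j,\dots,t_k$ can have negative exponents. Hence $R_\alpha t^dx^\alpha$ is smooth, and it lies in $\cA$ by \eqref{eq:sat}.

Dividing $t_j$ by $\lambda$ multiplies $x_1,\dots,x_j$ by $\lambda$ and fixes $q_{j+1},\dots,q_n$. As $\lambda\to\infty$, the coordinates $q_1,\dots,q_j$ decay exponentially. This gives the limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tech}]
By Lemma \ref{lem:smooth} the functions $\tilde Q=t^\rho Q$ and $\tilde P=t_1\cdots t_k\,t^\rho P$ lie in $\cA$. At a point with $t_k=0$, $q'=0$ and $t_1\cdots t_{k-1}\ne0$, the same lemma gives $\tilde Q=\lim_{t_k\to0}t^\rho Q(x,0)$. So $|\tilde Q|\ge c$ there. By continuity this holds on the whole compact set $\{t_k=0,\ q'=0\}=\bigcap_\epsilon\Sigma_\epsilon$. Thus $\tilde Q$ has no zeros on $\Sigma$ if $\epsilon$ is small, and
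\[
G=h/x_1=\tilde P/\tilde Q\in\cA.
\]

Let $G_j$ be the restriction of $G$ to the face $t_j=0$. Where the other $t_i$ are non-zero, Lemma \ref{lem:smooth} and the relation between $P_j$ and $Q_j$ give
\begin{equation}\label{eq:face}
G_j=\frac{f(x_1,\dots,x_j,0,\dots,0)}{x_1}=f(1,t_1,t_1t_2,\dots,t_1\cdots t_{j-1},0,\dots,0).
\end{equation}
By density, $G_j$ is a smooth function of $t_1,\dots,t_{j-1}$ alone. We view it as a function on $\Sigma$, and put $G_0=0$ and $G_{k+1}=G$. For $1\le i\le j\le k+1$, the restriction of $G_j$ to $t_i=0$ is $G_i$. Indeed, for $i<j\le k$ both are the restriction of $G$ to $t_i=t_j=0$, and the other cases hold by definition.

It follows that $G_l-G_{l-1}$ vanishes on the faces $t_1=0,\dots,t_{l-1}=0$. By Hadamard's lemma,
\[
G_l-G_{l-1}=t_1\cdots t_{l-1}\varphi_l\qquad(1\le l\le k+1)
\]
with $\varphi_l$ smooth. For $l\le k$ the function $\varphi_l$ depends only on $t_1,\dots,t_{l-1}$. The function $b=\varphi_{k+1}$ lies in $\cA$ by \eqref{eq:sat}. Now multiply by $x_1$, use $x_1t_1\cdots t_{l-1}=x_l$, and sum over $l$. By \eqref{eq:face} this gives \eqref{eq:struct}.
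\end{proof}

\subsection{On the derivatives of a heightlike function}
Put $\zeta_j=x_j+\ii\theta_j=-\log q_j$. For $j\le k$ consider the vector fields
\[
E_j=\sum_{a\le j}x_a\partial_{x_a}=-t_j\partial_{t_j},\qquad
\xi_j=\sum_{a\le j}x_a\partial_{\zeta_a}=\frac12\Big(E_j-\ii\sum_{a\le j}x_a\partial_{\theta_a}\Big),
\]
and for $l>k$ put $\xi_l=\partial_{q_l}$. If $\varphi\in\cA$, then $x_a\partial_{\theta_a}\varphi$ lies in $\cF_a$, and it lies in $\cA$ by \eqref{eq:sat}. Hence
\begin{equation}\label{eq:xi}
\xi_j\cA,\ \ov\xi_j\cA\subset\cA\cap t_jC^\infty(\Sigma)\quad(j\le k),\qquad \xi_l\cA,\ \ov\xi_l\cA\subset\cA\quad(l>k).
\end{equation}

Let $\Theta$ be the hermitian metric on the sector for which $\xi_1,\dots,\xi_n$ are orthogonal, with
\[
|\xi_j|^2=t_jx_{j+1}\quad(j\le k),\qquad|\xi_l|=1\quad(l>k).
\]
For $i\le j\le k$ we have
\begin{equation}\label{eq:lengths}
|\xi_j|\ge t_j,\qquad|\xi_j|\ge x_j^{-1/2},\qquad|\xi_i|\,|\xi_j|\ge t_ix_{j+1}\ge t_i.
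\end{equation}
The third inequality is an equality for $i=j$. For $i<j$ it follows from $x_{i+1}t_j\ge x_{j+1}$ and $t_i\le1$.

\begin{proposition}\label{prop:theta}
Let $h=f+b$ be heightlike. The forms $dq_j$, $\partial b$, $\ddb b$ and $\ddb h$ have bounded $\Theta$-norm on the sector, and $|\partial h|_\Theta=O(x_1^{3/2})$. The gradient of $f$ with respect to $x$ is bounded.
\end{proposition}

\begin{proof}
For $a,j\le k$, the value $dq_a(\xi_j)$ is $-x_aq_a$ if $a\le j$, and zero otherwise. So $|dq_a(\xi_j)|/|\xi_j|\le x_a^{3/2}e^{-x_a}$, which is bounded. For $l>k$ we have $|dq_l|_\Theta=1$. The bound on $\partial b$ follows from \eqref{eq:xi} and \eqref{eq:lengths}.

Consider a summand $x_l\varphi_l$ of $f$ in \eqref{eq:struct}. It depends only on $x_1,\dots,x_l$. Since $x_a\partial_{x_a}=E_a-E_{a-1}$, with $E_0=0$, its derivative with respect to $x_a$ is $O(x_l/x_a)=O(1)$ for $a\le l$. So the gradient of $f$ is bounded, $\xi_jh=O(x_1)$, and $|\partial h|_\Theta=O(x_1^{3/2})$.

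For the second derivatives it suffices, by hermitian symmetry, to evaluate on $(\xi_i,\ov\xi_j)$ with $i\le j$. If $j>k$, then $f$ does not contribute, and $\ddb b(\xi_i,\ov\xi_j)=\xi_i\ov\xi_jb=O(|\xi_i|)$ by \eqref{eq:xi}. If $i\le j\le k$, then for every function $\varphi$
\[
\ddb\varphi(\xi_i,\ov\xi_j)=\xi_i\ov\xi_j\varphi-\tfrac12\ov\xi_i\varphi.
\]
For $\varphi=b$ this is $O(t_i)$ by \eqref{eq:xi}. For $\varphi=x_l\varphi_l$ it equals $\frac14E_i(E_j-1)\varphi$. If $l\le j$ this vanishes, because $\varphi$ is homogeneous of weight one in $x_1,\dots,x_j$. If $l>j$ it equals $\frac14x_lE_i(E_j-1)\varphi_l=O(t_ix_{j+1})$. In all cases the result is $O(|\xi_i|\,|\xi_j|)$ by \eqref{eq:lengths}.
\end{proof}

\begin{lemma}\label{lem:vol}
For $a<2$ the function $x_1^a$ is integrable on the sector for the volume form of $\Theta$. A smooth form on the sector with $\Theta$-norm $O(x_1^a)$ has Lebesgue integrable coefficients in the coordinates $q$.
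\end{lemma}

\begin{proof}
The frame $(\xi_j)$ is triangular with respect to $(\partial_{\zeta_j})$, with diagonal entries $x_j$. Up to a constant, the volume form of $\Theta$ is therefore
\[
\prod_{j\le k}\frac{t_jx_{j+1}}{x_j^2}\,dx_j\,d\theta_j\cdot dV(q')=\frac1{x_1^2}\prod_{j\le k}\frac{dx_j}{x_j}\,d\theta_j\cdot dV(q').
\]
The first claim follows from the convergence of $\int_1^\infty x_1^{a-3}(\log x_1)^{k-1}dx_1$. For the second, wedge the form with the complementary products of the $dq_j$ and $d\ov q_j$, which are $\Theta$-bounded.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Singularities of the biextension metric}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose first that the monodromy is unipotent, and let $f_s=f$ be as in Lemma \ref{lem:f}. By Propositions \ref{prop:lead} and \ref{prop:lower}, $h$ is heightlike with recession function $f$ for every ordering of the variables. So \eqref{eq:struct} holds on every sector, with $b\in\cA$.

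In general the monodromy of an admissible variation is quasi-unipotent. It becomes unipotent after a substitution $q_j\mapsto q_j^m$, $j\le k$. This multiplies all $x_j$ and $\theta_j$ by $m$ and induces a finite covering between the spaces $\Sigma$. Hence \eqref{eq:struct} descends, with $f$ defined by the logarithms of the unipotent parts of the monodromy. The arguments below and Proposition \ref{prop:theta} therefore apply in general.

As $\Sigma$ is compact, $b$ is bounded. Uniqueness holds because a bounded homogeneous function of weight one is zero.

For the continuity in (1), take a point of $U_\epsilon$ with $q_1=0$ and $q_2\cdots q_k\ne0$. Near it only the sectors in which $x_1$ is largest occur. For such a sector, the fibre of the proper map $\Sigma\to U$ over this point is empty or is a $\theta_1$-circle in the face $t_1=0$. The function $b$ is constant on this circle, since $\partial_{\theta_1}b\in\cF_1$. So $b$ has a limit along each sector adherent to the point. These limits agree, as each can be computed by letting $q_1\to0$ with the other coordinates fixed.

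Item (2) follows from \eqref{eq:xi}, because $x_jq_j\partial_{q_j}=\xi_{j-1}-\xi_j$, with $\xi_0=0$.

For (3), take the Taylor expansion of $b$ in $t_k=1/\min_jx_j$. Its remainder is uniform on $\Sigma$. Fix $x$, $\theta$ and $q'$, and replace $x$ by $\lambda x$. As $\lambda\to\infty$, the height differs from $(P/Q)(\lambda x,(0,q'))$ by an exponentially small amount. So the Taylor terms are the homogeneous terms in the expansion of this rational function in powers of $1/\lambda$. They are rational in $x$, and they depend neither on $\theta$ nor on the sector.

For (4), the second formula in \eqref{eq:struct} shows that $f$ is continuous on the closed cone $x_1\ge\dots\ge x_k\ge0$. Its gradient is bounded by Proposition \ref{prop:theta}. So $f$ is Lipschitz on each of these finitely many cones, and hence on $\RR^k_{\ge0}$. The rationality is Lemma \ref{lem:f}(3). If $\mu=\nu$, then $h$ is plurisubharmonic. Its average $\hat h(x)$ over $\theta$ at $q'=0$ is then convex, and so is $f(x)=\lim_{\lambda\to\infty}\hat h(\lambda x)/\lambda$.
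\end{proof}

\subsection{The Lear extension}\label{sec:lear}
By \cite[\S1 and Theorem 233]{BP}, the bundle $\cP_\nu$ extends to a line bundle $\ov\cP$ on $\Xb$ whose local generators $s$ are admissible. Two local generators differ by a unit, so they have the same function $f_s$. By Lemma \ref{lem:f}, the function $f_s$ at a point near the origin of $U$ is the restriction of the one at the origin to the corresponding face of $\RR^k_{\ge0}$.

Consequently the rational number $a_i=f_s(\mathbf e_i)$ is constant along $D_i$. Likewise the restriction $J_Z$ of the height jump to $\RR^{I(Z)}_{\ge0}$ is the same at all points of a stratum $Z$. If $Z\subset Z'$, then $J_{Z'}$ is the restriction of $J_Z$ to a face. By convexity $J_Z\ge0$. On $L=\ov\cP+\sum_ia_iD_i$ the metric has the local potential
\begin{equation}\label{eq:pot}
h-\sum_ia_ix_i=-J(x)+b.
\end{equation}
Near a smooth point of $D$, in a chart centred there, we have $J=0$ and $b$ is continuous. So $L$ is the Lear extension.

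\begin{proof}[Proof of Corollary \ref{cor:cont}]
If the potential \eqref{eq:pot} is continuous, then $J$ is bounded. So $J=0$ and $f_s$ is linear.

Conversely, let $f_s$ be linear. Then $b$ is plurisubharmonic on $U\cap X$, so its average $\hat b(x)$ over $\theta$ at $q'=0$ is convex. Hence $c(x)=c_0(x,0)=\lim_{\lambda\to\infty}\hat b(\lambda x)$ is convex on $\RR^k_{>0}$, and homogeneous of weight zero. For $x,y\in\RR^k_{>0}$ and $0<r<1$ this gives
\[
c(x+y)\le(1-r)\,c\Big(\frac{x}{1-r}\Big)+r\,c\Big(\frac yr\Big)=(1-r)c(x)+r\,c(y).
\]
Letting $r\to0$ we get $c(x+y)\le c(x)$. For fixed $x$, every ray in $\RR^k_{>0}$ contains a point of the form $x+y$. So $c$ is constant. Since $b$ is smooth on $\Sigma$, we have $b=c+O(|q'|+1/\min_jx_j)$, and $b$ has a limit at the origin. The same argument applies at all nearby points of $D$, where $f_s$ is again linear. So $b$ extends continuously.
\end{proof}

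\subsection{Local integrability}

\begin{proof}[Proof of Theorem \ref{thm:int}]
By Proposition \ref{prop:theta} the form $\beta$ is $\Theta$-bounded on each sector. Moreover $h_\alpha=O(x_1)$ and $|\partial h_\alpha|_\Theta=O(x_1^{3/2})$. So (1) and (2) follow from Lemma \ref{lem:vol}.

For (3), note that $d\beta$ is a sum of forms of the same kind as $\beta$. Let $\chi$ be a smooth function equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and put $\chi_T=\chi((x_1+\dots+x_k)/T)$. By \eqref{eq:lengths} we have $|d(x_1+\dots+x_k)|_\Theta=O(x_1^{3/2})$. As $x_1\le2T$ on the support of $\chi_T$, we get $|d\chi_T|_\Theta=O(x_1^{1/2})$ uniformly in $T$. For a test form $\psi$, Lemma \ref{lem:vol} and dominated convergence give $\int d\chi_T\wedge\beta\wedge\psi\to0$. Letting $T\to\infty$ in $\int d(\chi_T\beta\wedge\psi)=0$ proves (3).

Finally, take the Tate curve $\CC^\times/q^{\ZZ}$ with a constant section $c$, $|c|\ne1$. By the explicit formula in \cite[\S2.4]{BHJ}, a suitable admissible section has height $(\log|c|)^2/x$. Then $dd^ch$ is a non-zero multiple of $x^{-3}dx\wedge d\theta$, so $x^2dd^ch$ is not integrable.
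\end{proof}

\subsection{The integral of the top power of the curvature}

\begin{proof}[Proof of Theorem \ref{thm:cw}]
We replace the metric by a model with the same singularities, and then let the curvature of the model concentrate along the strata.

\smallskip\noindent\emph{Step 1: convex models.}
Let $Z$ be a stratum and $I=I(Z)$. For $x\in\RR^I$ let $x^+$ be the vector of positive parts. Since $f_Z$ is convex, homogeneous and non-decreasing, $x\mapsto f_Z(x^+)$ is the support function of $K_Z$. Convolve it in each variable with a fixed smooth probability density supported in $[-1,1]$. The result is a smooth convex function $\Phi_Z$ at bounded distance from $f_Z(x^+)$. The image of its gradient lies in $K_Z$ and contains the interior of $K_Z$. The change of variables $m=\nabla\Phi_Z$ gives, for continuous $G$,
\begin{equation}\label{eq:MA}
\int_{\RR^I}G(\nabla\Phi_Z)\det(\operatorname{Hess}\Phi_Z)\,dx=\int_{K_Z}G(m)\,dm.
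\end{equation}
If $Z\subset Z'$ and $I'=I(Z')$, then
\begin{equation}\label{eq:glue}
\Phi_Z(x)=\Phi_{Z'}\big((x_i)_{i\in I'}\big)\qquad\text{whenever }x_l\le-1\text{ for all }l\in I\setminus I'.
\end{equation}

Choose smooth metrics on the bundles $\mathcal O(D_i)$. Let $y_i$ be minus the logarithm of the norm of the canonical section, and let $\sigma_i$ be the curvature form, so that $dd^cy_i=\sigma_i$ on $X$. Cover $\Xb$ by finitely many small polydisks adapted to $D$. On one whose smallest stratum is $Z$, put
\[
\phi_T=\Phi_Z\big((y_i-T)_{i\in I(Z)}\big).
\]
By \eqref{eq:glue}, for large $T$ these functions glue to a smooth function $\phi_T$ on $X$.

\smallskip\noindent\emph{Step 2: comparison with the model.}
Choose a smooth metric $\|\cdot\|_0$ on $L-BD$, with curvature $\omega_0$, and put $\phi=\log(\|\cdot\|_0/\|\cdot\|)$. Then $\omega=\omega_0+dd^c\phi$ on $X$. By \eqref{eq:pot} and Theorem \ref{thm:main} we have locally $\phi=f_Z(x)+O(1)$. So $\phi-\phi_T$ is bounded for each $T$. Put $\omega_T=\omega_0+dd^c\phi_T=\vartheta_T+S_T$, where locally
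\[
\vartheta_T=\omega_0+\sum_i(\partial_i\Phi_Z)\,\sigma_i,\qquad S_T=\frac{\ii}{\pi}\sum_{i,l}(\partial_i\partial_l\Phi_Z)\,\partial y_i\wedge\bar\partial y_l\ge0.
\]
Here the derivatives are evaluated at $(y_i-T)_i$. The forms $\vartheta_T$ are uniformly bounded.

Let $\kappa$ be a K\"ahler form on $\Xb$. The functions $\phi-B\sum y_i$ and $\phi_T-B\sum y_i$ are bounded above, as $J_Z\ge0$. For large $C$ they therefore extend to $(\omega_0+B\sum\sigma_i+C\kappa)$-plurisubharmonic functions on $\Xb$. On a compact K\"ahler manifold, two such functions with bounded difference have the same finite non-pluripolar Monge--Amp\`ere mass \cite[Theorem 1.16]{BEGZ}, \cite{WN}. That is, $\int_X(\omega+C\kappa)^n=\int_X(\omega_T+C\kappa)^n$ for all large $C$. Both integrands are polynomials in $C$, so by interpolation
\[
\int_X\omega^n=\int_X\omega_T^n.
\]

\smallskip\noindent\emph{Step 3: the limit $T\to\infty$.}
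Work in one polydisk, with $D=\{q_1\cdots q_k=0\}$ and model $\Phi$, and let $\psi$ be the corresponding member of a partition of unity. The polydisk being small, the functions $\tilde q_i=e^{-y_i}q_i/|q_i|$ for $i\le k$ and $\tilde q_l=q_l$ for $l>k$ form smooth coordinates. Let $dV$ be their Lebesgue measure. We expand
\[
\omega_T^n=\sum_p\frac{n!}{(n-p)!}\sum_{|I|=|I'|=p}\Phi_{I,I'}\ \eta_{I,I'}\wedge\vartheta_T^{n-p},\qquad
\eta_{I,I'}=\bigwedge_{a=1}^p\frac{\ii}{\pi}\,\partial y_{i_a}\wedge\bar\partial y_{i'_a}.
\]
Here $\Phi_{I,I'}$ is the $(I,I')$ minor of the Hessian of $\Phi$ at $(y_i-T)_i$. By \eqref{eq:glue} it vanishes unless $y_l\ge T-1$ for all $l\in I\cup I'$. Consider the positive measures
\[
\lambda_{I,T}=\Phi_{I,I}\prod_{i\in I}\frac{1}{2\pi|\tilde q_i|^2}\,dV=\Phi_{I,I}\prod_{i\in I}\frac{dy_i\,d\theta_i}{2\pi}\ dV\big((\tilde q_l)_{l\notin I}\big).
\]
As a function of $(y_i)_{i\in I}$ alone, $\Phi$ is convex with gradient in $[0,B]^I$. So the integral of $\Phi_{I,I}$ over these variables is at most $B^p$. Hence $\lambda_{I,T}$ has bounded total mass, and
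\begin{equation}\label{eq:small}
\lambda_{I,T}\{y_l\ge T-1\}\longrightarrow0\qquad(l\notin I).
\end{equation}

The form $\eta_{I,I'}$ is $O(\prod_{i\in I}|\tilde q_i|^{-1}\prod_{i\in I'}|\tilde q_i|^{-1})$, and $\Phi_{I,I'}^2\le\Phi_{I,I}\Phi_{I',I'}$ because the Hessian is positive semidefinite. By Cauchy--Schwarz and \eqref{eq:small}, the integrals of the terms with $I\ne I'$ tend to zero.

Now let $I=I'$, and let $Z$ be the stratum given in the polydisk by $q_i=0$, $i\in I$. The form $\tilde q_i\partial y_i$ is smooth, and equals $-\frac12d\tilde q_i$ at the points of $D_i$. Therefore
\[
\psi\,\Phi_{I,I}\,\eta_{I,I}\wedge\vartheta_T^{n-p}=G(\tilde q,\nabla\Phi)\,\lambda_{I,T}
\]
for a continuous function $G(\tilde q,m)$ independent of $T$, whose restriction to $Z$ is the density of $\psi(\omega_0+\sum m_i\sigma_i)^{n-p}|_Z$. On the support of $\lambda_{I,T}$ we have $\tilde q_i=O(e^{-T})$ for $i\in I$. By \eqref{eq:glue} and \eqref{eq:small} we may replace $\Phi$ by $\Phi_Z$ in the limit. By \eqref{eq:MA}, the integral of this term thus tends to
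\[
\int_{K_Z}\Big(\int_Z\psi\,\big(\omega_0+\sum_{i\in I}m_i\sigma_i\big)^{n-p}\Big)dm.
\]
Summing over $I$ and over the partition of unity proves \eqref{eq:cw}.

\smallskip\noindent\emph{Step 4: surfaces.}
Let $n=2$. Since $K_{D_i}=[0,B]$, formula \eqref{eq:cw} becomes
\[
\int_X\omega^2=L^2-2\sum_{p\in\Ds}\big(B^2-\operatorname{area}K_p\big).
\]
Put $j(t)=J_p(t,1)$. This function is concave, with $0\le j(t)\le B\min(t,1)$. The map $m\mapsto(B,B)-m$ sends $[0,B]^2\setminus K_p$ to the region between the coordinate axes and the arc $t\mapsto\nabla J_p(t,1)=(j',j-tj')$. The area of this region is $-\frac12\int_0^\infty jj''\,dt=\frac12\int_0^\infty(j')^2dt$. This proves \eqref{eq:surf}.
\end{proof}

\subsection{A transcendental volume}

\begin{proof}[Proof of Corollary \ref{cor:trans}]
Consider a section of a family of elliptic curves with unipotent monodromy, near a double point of $D$. By the explicit formula in \cite[\S1.3]{BHJ}, the height jump is zero or of the form
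\begin{equation}\label{eq:ell}
\frac{A_1A_2(c_1-c_2)^2x_1x_2}{A_1x_1+A_2x_2},\qquad A_1,A_2>0.
\end{equation}
Here $A_i$ and $A_ic_i$ are the orders along the two branches of the Tate parameter and of the section in the Tate uniformization. For a jump of the form \eqref{eq:ell}, the integral in \eqref{eq:surf} is rational.

Let $S\to\mathbb P^1$ be the elliptic surface obtained by blowing up the nine base points of the Hesse pencil $X_0^3+X_1^3+X_2^3=3\lambda X_0X_1X_2$. It has four singular fibres, all triangles, with twelve nodes in total. On the union of the smooth fibres, the diagonal is a section $\nu_1$ of the pulled back elliptic fibration. At a node we have $A_1=A_2=3$ and $c_1-c_2=\pm\frac13$, so the jump is $x_1x_2/(3(x_1+x_2))$. At any other point of $S$ there is at most one boundary branch. So every pull-back of $\nu_1$ has zero jump over such a point.

Let $p$ be the node $(1:0:0)$. For general linear forms $\ell,\ell'$ consider the rational self-map
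\[
\tau=(\ell'^2:X_1^2:X_2\ell)
\]
of $S$. It is regular at the twelve nodes. It fixes $p$, and near $p$ it sends the affine coordinates $(q_1,q_2)$ to $(q_1^2,q_2)$ up to units. It sends the other eleven nodes to points that are not nodes. Blowing up $S$ away from $p$, we obtain a surface $\Xb$ on which $\tau$ is a morphism, with a simple normal crossings divisor $D$ outside which $\nu_1$ and $\tau^*\nu_1$ are defined, such that $D=\{q_1q_2=0\}$ near $p$.

Take $\nu=(\nu_1,\tau^*\nu_1)$ in the product of the two elliptic fibrations. Its height jump is the sum of the two jumps. At a double point of $D$ other than $p$, at least one of the two vanishes, so the contribution to \eqref{eq:surf} is rational. At $p$ we have
\[
J_p(t,1)=\frac13\Big(\frac{t}{t+1}+\frac{2t}{2t+1}\Big).
\]
Using $\int_0^\infty(t+1)^{-2}(2t+1)^{-2}dt=3-4\log2$, we find
\[
\int_0^\infty\Big(\frac{d}{dt}J_p(t,1)\Big)^2dt=\frac19\Big(\frac13+\frac23+4(3-4\log2)\Big)=\frac{13-16\log2}{9}.
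\]
Since $L^2\in\QQ$, the corollary follows from \eqref{eq:surf}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} P. Aluffi, \emph{Segre classes as integrals over polytopes}. J. Eur. Math. Soc. 18 (2016), 2849--2863.

\bibitem{ABBF} O. Amini, S. Bloch, J. I. Burgos Gil, J. Fres\'an, \emph{Feynman amplitudes and limits of heights}. Izv. Math. 80 (2016), 813--848.

\bibitem{BBHJ} A. M. Botero, J. I. Burgos Gil, D. Holmes, R. de Jong, \emph{Chern--Weil and Hilbert--Samuel formulae for singular hermitian line bundles}. arXiv:2112.09007.

\bibitem{BEGZ} S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi, \emph{Monge--Amp\`ere equations in big cohomology classes}. Acta Math. 205 (2010), 199--262.

\bibitem{BP} P. Brosnan, G. Pearlstein, \emph{Jumps in the Archimedean height}. Duke Math. J. 168 (2019), 1737--1842. Numbering as in arXiv:1701.05527.

\bibitem{BHJ} J. I. Burgos Gil, D. Holmes, R. de Jong, \emph{Singularities of the biextension metric for families of abelian varieties}. Forum Math. Sigma 6 (2018), e12.

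\bibitem{BHJ2} J. I. Burgos Gil, D. Holmes, R. de Jong, \emph{Positivity of the height jump divisor}. Int. Math. Res. Not. (2019); arXiv:1701.00370.

\bibitem{BKK} J. I. Burgos Gil, J. Kramer, U. K\"uhn, \emph{The singularities of the invariant metric on the line bundle of Jacobi forms}. In: Recent Advances in Hodge Theory, London Math. Soc. Lecture Note Ser. 427 (2016), 45--77.

\bibitem{CK82} E. Cattani, A. Kaplan, \emph{Polarized mixed Hodge structures and the local monodromy of a variation of Hodge structure}. Invent. Math. 67 (1982), 101--115.

\bibitem{CK89} E. Cattani, A. Kaplan, \emph{Degenerating variations of Hodge structure}. Ast\'erisque 179--180 (1989), 67--96.

\bibitem{CKS} E. Cattani, A. Kaplan, W. Schmid, \emph{Degeneration of Hodge structures}. Ann. of Math. 123 (1986), 457--535.

\bibitem{GZ} Z. Gao, S.-W. Zhang, \emph{Heights of Ceresa and Gross--Schoen cycles}. arXiv:2407.01304.

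\bibitem{Ha90} R. Hain, \emph{Biextensions and heights associated to curves of odd genus}. Duke Math. J. 61 (1990), 859--898.

\bibitem{Ha13} R. Hain, \emph{Normal functions and the geometry of moduli spaces of curves}. In: Handbook of Moduli, Vol. I, International Press, 2013.

\bibitem{HP} T. Hayama, G. Pearlstein, \emph{Asymptotics of degenerations of mixed Hodge structures}. Adv. Math. 273 (2015), 380--420.

\bibitem{dJS} R. de Jong, F. Shokrieh, \emph{Jumps in the height of the Ceresa cycle}. Preprint, 2021.

\bibitem{Ka85} M. Kashiwara, \emph{The asymptotic behavior of a variation of polarized Hodge structure}. Publ. RIMS 21 (1985), 853--875.

\bibitem{Ka86} M. Kashiwara, \emph{A study of variation of mixed Hodge structure}. Publ. RIMS 22 (1986), 991--1024.

\bibitem{KNU08} K. Kato, C. Nakayama, S. Usui, \emph{$\mathrm{SL}(2)$-orbit theorem for degeneration of mixed Hodge structure}. J. Algebraic Geom. 17 (2008), 401--479.

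\bibitem{KNU18} K. Kato, C. Nakayama, S. Usui, \emph{Classifying spaces of degenerating mixed Hodge structures, IV: The fundamental diagram}. arXiv:1602.00811.

\bibitem{Pe00} G. Pearlstein, \emph{Variations of mixed Hodge structure, Higgs fields, and quantum cohomology}. Manuscripta Math. 102 (2000), 269--310.

\bibitem{Pe06} G. Pearlstein, \emph{$\mathrm{SL}_2$-orbits and degenerations of mixed Hodge structure}. J. Differential Geom. 74 (2006), 1--67.

\bibitem{PP} G. Pearlstein, C. Peters, \emph{Differential geometry of the mixed Hodge metric}. arXiv:1407.4082.

\bibitem{Ra} A. Rashkovskii, \emph{Tropical analysis of plurisubharmonic singularities}. arXiv:0709.1826.

\bibitem{Sch} W. Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}. Invent. Math. 22 (1973), 211--319.

\bibitem{SZ} J. Steenbrink, S. Zucker, \emph{Variation of mixed Hodge structure. I}. Invent. Math. 80 (1985), 489--542.

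\bibitem{WN} D. Witt Nystr\"om, \emph{Monotonicity of non-pluripolar Monge--Amp\`ere masses}. arXiv:1703.01950.

\end{thebibliography}
\end{document}
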